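\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\tmix}{t_{\rm mix}}
\newenvironment{proof}{\textbf{Proof.}}{\hfill $\Box$\\}

\begin{document}

\title{A second phase transition for the contact process on the Erd\H{o}s-R\'enyi graph: explicit bounds for the time to metastability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study how long the contact process on the giant component of a sparse Erd\H{o}s-R\'enyi graph takes to reach its metastable distribution. Our results cover every mean degree $\sigma>1$ and every infection rate above the critical value of the limiting tree. Inside this long survival phase we find a second phase transition. It is located at the critical value of the contact process on $\Z$, whatever the value of $\sigma$. Above this point the mixing time is of order $\log N$. At the point itself it is larger, but at most a power of $\log N$. Below it the mixing time is polynomial in $N$, and we bound the exponent from both sides in terms of the one-dimensional correlation length.
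\end{abstract}

\paragraph{Keywords:} Contact process, metastability, quasi-stationary distribution, mixing time, Griffiths phase.

\section{Introduction}\label{sec:intro}

In the contact process \cite{Harris}, an infected node of a graph recovers at rate $1$ and passes the infection to each neighbour at rate $\tau$. On $\Z$ there is a critical value $\tau_c\approx1.65$ above which the infection can survive forever. Below $\tau_c$, the probability that it travels a distance $n$ is $e^{-n/\xi+o(n)}$, where the correlation length $\xi=\xi(\tau)$ diverges as $\tau\uparrow\tau_c$. We refer to \cite{Liggett} for this theory.

On a finite graph with $N$ nodes extinction is certain, and one asks whether it takes exponentially long. For the Erd\H{o}s-R\'enyi graph with mean degree $\sigma$, Cator and Don \cite{CD} gave explicit infection rates for which it does, provided that $\sigma>4\log(2)$. Bhamidi, Nam, Nguyen and Sly \cite{BNNS} proved that both a short and a long survival phase exist for every $\sigma>1$, and that the critical value $\tau_1(\sigma)$ of the Poisson($\sigma$) Galton-Watson tree is positive. Nam, Nguyen and Sly \cite{NNS} obtained long survival for all $\tau>\tau_1(\sigma)$ and conjectured that this is the exact threshold; see also \cite{JLM}.

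Long survival is one half of metastability. The other half is that the process forgets its initial state and settles in a metastable distribution, and the time this takes is much less understood. For $\tau>\tau_c$, general coupling arguments work on time scales of order $N$ up to logarithms \cite{MMVY,SV}. On random regular graphs, Lalley and Su \cite{LS} showed that a surviving infection reaches its equilibrium density in logarithmic time throughout the supercritical phase. One might expect the same of the Erd\H{o}s-R\'enyi graph.

We show that this is true only above $\tau_c$. Let $\tmix$ be the time after which the process on the giant component, started anywhere and conditioned to be alive, is close in total variation to its quasi-stationary distribution. Let $\sigma_*<1$ solve $\sigma_*e^{-\sigma_*}=\sigma e^{-\sigma}$. For every $\sigma>1$ we have $\tau_1(\sigma)<\tau_c$, and the following holds with high probability.
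\begin{enumerate}
\item If $\tau>\tau_c$, then $\tmix$ is of order $\log N$.
\item If $\tau=\tau_c$, then $\log N\ll\tmix\leq(\log N)^{17}$.
\item If $\tau_1(\sigma)<\tau<\tau_c$, then, with a constant $K_\sigma$ that does not depend on $\tau$,
\[
\frac{1}{(\sigma-\log\sigma)\,\xi+K_\sigma}-o(1)\leq\frac{\log\tmix}{\log N}\leq\frac{1}{(\sigma-\log\sigma-\sigma_*)\,\xi}+o(1).
\]
Convergence takes polynomial time even if all nodes are initially infected.
\end{enumerate}
So the long survival phase splits in two, at a point that does not depend on the mean degree. Although the graph is locally a tree of exponential growth, the exponent of $\tmix$ vanishes like $1/\xi$ and thus has one-dimensional critical behaviour.

The slow regime is caused by rare regions. Polynomial time scales of this origin are known as Griffiths effects. They have been studied for the extinction time in the short survival phase \cite{MJCO,Durrett,NS}, whereas here they occur while the extinction time is exponential. Long paths are known to slow down random walk on the giant component \cite{FR,BKW}, but only by a logarithmic factor. Our transition is also different from the one found by Fernley \cite{Fernley} on random regular graphs, which concerns reinfections and lies at the local survival threshold of the tree.

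Most of the work goes into showing that rare regions are the only obstacle: as soon as an infection has visited a large multiple of $\log N$ nodes, it joins the rest of the epidemic in logarithmic time. Section \ref{sec:coupling} reduces mixing to a statement about infection paths, and Section \ref{sec:path} contains the one-dimensional estimates. Section \ref{sec:ER} proves the claim just made, and Section \ref{sec:regimes} treats the three regimes.

\section{Coupling with the fully infected process}\label{sec:coupling}

We use the graphical representation on a graph $G=(V,E)$. Each node carries recovery marks at rate $1$, and each ordered pair of neighbours carries arrows at rate $\tau$. We write $(x,s)\to(y,t)$ if some path leads from $(x,s)$ to $(y,t)$, moving forward in time, jumping along arrows and avoiding marks. Let
\[
I_t^A=\{y:A\times\{0\}\to(y,t)\},\qquad R_t^x=\bigcup_{s\leq t}I_s^{x}.
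\]
Reversing time and all arrows preserves the law of the construction. This is called duality. Constants $c,C>0$ may depend on $\sigma$ and $\tau$ and may change from line to line.

Let $G$ be finite and connected, and let $T$ be the extinction time of $I^V$. Each of the intervals $[0,t],[t,2t],\ldots$ independently blocks all paths with probability $\P(T\leq t)$. Therefore
\begin{equation}\label{eq:early}
\P(T>jt)\leq\P(T>t)^j\qquad\text{and}\qquad\P(T\leq t)\leq t/\E[T].
\end{equation}

The process is irreducible on the nonempty sets, so it has a unique quasi-stationary distribution $\mu$ \cite{DaSe}. This is the metastable distribution: a process started from $\mu$ and conditioned to be alive at time $t$ again has law $\mu$. For $A\neq\emptyset$, let $\mu_t^A$ be the law of $I_t^A$ given $I_t^A\neq\emptyset$, and define
\[
d(t)=\max_{A\neq\emptyset}\|\mu_t^A-\mu\|_{TV},\qquad\tmix=\inf\{t:d(t)\leq1/4\}.
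\]
By the Markov property, $\mu$ and all $\mu_t^A$ with $t\geq s$ are convex combinations of the measures $\mu_s^B$. In particular, $d$ is nonincreasing.

Say that $[s,t]$ has a \emph{mismatch} if there are $x,y$ with $(x,s)\to V\times\{t\}$ and $V\times\{s\}\to(y,t)$, but $(x,s)\not\to(y,t)$. If there is no mismatch, all infections that start at time $s$ and are alive at time $t$ coincide at time $t$.

\begin{lemma}\label{lem:upper}
Let $D$ be the diameter of $G$, let $\rho=e^{-2}(1-e^{-\tau})$, and put
\[
\beta=2\,\P([0,t]\text{ has a mismatch})+\P(T\leq2t).
\]
If $\beta\leq\frac12$, then $d(2t)\leq8|V|\rho^{-D}\beta$.
\end{lemma}

\begin{proof}
Since $\P(T>t)\geq\frac12$, some node $y$ has $\P(I_t^y\neq\emptyset)\geq1/(2|V|)$. A node at distance $k$ from $y$ infects $y$ at time $k$ with probability at least $\rho^k$. So for every $A\neq\emptyset$, the event $E=\{I_t^A\neq\emptyset\}$ has probability at least $a:=\rho^D/(2|V|)$.

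Let $J$ be the set reached at time $2t$ from $V\times\{t\}$. It is independent of $E$. Suppose that $E$ occurs, that $T>2t$, and that neither $[0,t]$ nor $[t,2t]$ has a mismatch. Then $I_t^A=I_t^V$, hence $I_{2t}^A\neq\emptyset$, and hence $I_{2t}^A=J$. Given $E$, the law of $I_{2t}^A$ is therefore within $\beta/a$ of the law of $J$. Conditioning further on $I_{2t}^A\neq\emptyset$ changes it by at most $\beta/a$. So every $\mu_{2t}^A$, and by convexity also $\mu$, is within $2\beta/a$ of the law of $J$.
\end{proof}

For lower bounds we use two infections that stay apart.

\begin{lemma}\label{lem:lower}
Let $U_1,U_2\subseteq V$ be disjoint. If there are $A_1,A_2$ such that $\mu_t^{A_i}(\{I:I\subseteq U_i\})\geq\frac45$ for $i=1,2$, then $\tmix\geq t$.
\end{lemma}

\begin{proof}
One of the two events has $\mu$-probability at most $\frac12$, so $d(t)>\frac14$.
\end{proof}

\section{The contact process on a path}\label{sec:path}

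Let $r_t$ be the rightmost infected site of the process on $\Z$ started from $(-\infty,0]$. Let $S_n$ be the extinction time on the path $\{0,\ldots,n\}$, started with all sites infected. We rely on the following classical results.
\begin{itemize}
\item[(F1)] If $\tau<\tau_c$, then on $\Z$ we have $\P(I_t^0\neq\emptyset)\leq Ce^{-ct}$ \cite[Chapter VI]{Liggett}.
\item[(F2)] If $\tau=\tau_c$, then $r_t/t\to0$ almost surely \cite[Chapter VI]{Liggett}. Moreover, $S_n/n\to\infty$ and $S_n/n^4\to0$ in probability \cite{DST}.
\item[(F3)] If $\tau>\tau_c$, there is a $B$ such that $\P(r_{Bn}<n)\leq Ce^{-cn}$ \cite{DG}. Moreover, $\frac1n\log S_n$ converges in probability to a positive constant \cite{DS}.
\end{itemize}

Let $p_n(u)$ be the probability that the process on $\{0,\ldots,n\}$ started from $\{0\}$ infects $n$ by time $u$, and let $p_n=p_n(\infty)$. The strong Markov property gives $p_{m+n}(u+v)\geq p_m(u)p_n(v)$. We can therefore define the correlation length by
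\begin{equation}\label{eq:xi}
\frac1\xi=\lim_{n\to\infty}-\frac1n\log p_n=\inf_{n\geq1}-\frac1n\log p_n.
\end{equation}
In particular, $p_n\leq e^{-n/\xi}$ and $1/\xi\leq\log(1+1/\tau)$.

\begin{lemma}\label{lem:crossing}
\begin{enumerate}
\item If $\tau<\tau_c$, then $\xi<\infty$. For every $\eps>0$ there is an integer $b$ such that $p_n(bn)\geq e^{-(1/\xi+\eps)n}$ for large $n$.
\item If $\tau=\tau_c$, then $p_n(n^5)\geq cn^{-8}$ for large $n$.
\item As $\tau\uparrow\tau_c$, we have $\xi\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
To reach $n$, the infection must either be alive at time $\eta n$ or advance $n$ steps before that time. For small $\eta$, both events have exponentially small probability, by (F1) and a Poisson tail bound. So $\xi<\infty$. Now choose $m$ and $u$ with $p_m(u)\geq e^{-(1/\xi+\eps/2)m}$. The first statement follows from $p_n(u\lceil n/m\rceil)\geq p_m(u)^{\lceil n/m\rceil}$.

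For the second statement we use a standard branching comparison. Consider the process restricted to $\{-n,\ldots,n\}$ and started from $\{0\}$. Let $\varphi_n$ be the expected number of arrows that its infected sites send out of this interval. Let each such arrow start an independent copy of the restricted process, centred at the endpoint of the arrow, and iterate. A site in the union of all copies infects each neighbour at rate at least $\tau$ and leaves the union at rate at most $1$. So the union dominates the process on $\Z$, which therefore dies out if $\varphi_n<1$. Since $\varphi_n$ is continuous in $\tau$, we have $\varphi_n\geq1$ at $\tau_c$.

The restricted process can infect $n$ only if site $0$, while infected, sends an arrow to site $1$ that is followed by a path to $n$ inside $\{1,\ldots,n\}$. This has probability at most $\tau\E[S_{2n}]p_{n-1}$. Afterwards, site $n$ is infected for an expected time of at most $\E[S_{2n}]$. Hence
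\[
1\leq\varphi_n\leq2\tau^2\,\E[S_{2n}]^2\,p_{n-1}.
\]
By (F2) and \eqref{eq:early}, for large $n$ we have $\E[S_{2n}]\leq2n^4$ and $\P(S_n>n^5)\leq2^{-n}$. So $p_n\geq cn^{-8}$ and $p_n(n^5)\geq p_n-2^{-n}$.

Finally, $p_n$ is continuous in $\tau$. By \eqref{eq:xi}, $\limsup_{\tau\uparrow\tau_c}1/\xi\leq(8\log n+C)/n$ for every large $n$.
\end{proof}

Above $\tau_c$, an infection cannot remain both alive and small for long on any graph that contains long paths.

\begin{lemma}\label{lem:restart}
Let $\tau>\tau_c$. There is an integer $b$ such that the following holds for large $n$. If every node of a finite graph is the starting point of a self-avoiding path with $n$ edges, then for every node $x$
\[
\P(I_{bn}^x\neq\emptyset,\ |R_{bn}^x|\leq n)\leq e^{-n}.
\]
\end{lemma}

\begin{proof}
First consider the process on $\{0,\ldots,n\}$ started from $\{0\}$. Let $H$ be the event that it infects $n$, and let $X$ be the time at which it either infects $n$ or dies out.

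Let $F_k$ be the event that $\{0,\ldots,k\}$ carries two infection paths: one from site $0$ to site $k$ during $[0,Bk]$, and one from time $0$ to time $2Bk$. The first exists if $r_{Bk}\geq k$. The second fails to exist with probability at most $2Bk/\E[S_k]$. By (F3), $\P(F_k^c)\leq Ce^{-ck}$.

Suppose that $k\leq n$, that $F_k$ occurs, and that the process is alive at time $Bk$. On a line, two paths that cross must meet. A surviving path either reaches $k$ or meets the first path of $F_k$, so site $k$ is infected by time $Bk$. The path that infects it meets the second path of $F_k$, so the process is alive at time $2Bk\geq B(k+1)$. By induction, being alive at time $Bk$ implies $H$ on the event $\bigcap_{j\geq k}F_j$. Consequently
\[
\P(X>Bk,\ H^c)\leq Ce^{-ck}\qquad(k\leq n).
\]
Taking a fixed large $k$ and using Harris' inequality, we also get $\P(H)\geq c_0>0$, uniformly in $n$. In the same way, $X>jBn$ requires that none of $j$ consecutive time intervals of length $Bn$ contains a path from $0$ to $n$. So $\P(X>jBn)\leq(Ce^{-cn})^j$. It follows that for some $\eta>0$ and all large $n$,
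\[
\E[e^{\eta X};H^c]\leq1-c_0/2,\qquad\E[e^{\eta X}]\leq Ce^{\eta Bn}.
\]

On the given graph, follow the infection restricted to a path with $n$ edges starting at $x$. Whenever the restricted infection dies out while $I^x$ is alive, start again from a currently infected node. The trials are independent copies of the one above, and a successful trial visits $n+1$ nodes. The total time $Y$ up to the first success satisfies $\E[e^{\eta Y}]\leq(2/c_0)Ce^{\eta Bn}$. The event in the lemma implies $Y>bn$, so Markov's inequality completes the proof.
\end{proof}

\section{Metastability on the Erd\H{o}s-R\'enyi graph}\label{sec:ER}

Fix $\sigma>1$. Let $G_N$ be the Erd\H{o}s-R\'enyi graph with edge probability $\sigma/N$, and let $\C_N$ be its largest component. From now on, $T$, $\mu$, $d$ and $\tmix$ refer to $\C_N$. We write $\P_G$ for probabilities given the graph, and $\P$ for the joint law. The abbreviation w.h.p.\ refers to the randomness of the graph.

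We use the following facts. W.h.p., $\C_N$ has linear size and all other components have size $O(\log N)$. For any fixed tree and any fixed positive mean degree, the number of components isomorphic to that tree is w.h.p.\ linear \cite{Bollobas}. W.h.p., $\C_N$ has diameter $O(\log N)$ \cite{RW} and contains a path of linear length \cite{AKS}.

\subsection{A criterion for survival on the tree}

On the Poisson($\sigma$) Galton-Watson tree, start the process from the root and restrict it to depths smaller than $h$. Let $Z_h$ be the number of nodes at depth $h$ that receive an arrow from an infected node.

\begin{lemma}\label{lem:tree}
If $\tau>\tau_1(\sigma)$, then $\E[Z_h]\to\infty$. Moreover, $\tau_1(\sigma)<\tau_c$.
\end{lemma}

\begin{proof}
The expected number of nodes infected by time $t$ is at most $\sum_h(\sigma\tau t)^h/h!<\infty$. So, almost surely, the process survives if and only if it infects infinitely many nodes.

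Suppose the survival probability is $\theta>0$. Let $Y_h$ be the number of nodes at depth $h$ that are ever infected in the tree cut at depth $h$. Then $\P(Y_h\geq1)\geq\theta$. If $Y_h\geq1$ and none of these nodes has a child, the largest depth reached by the full process is exactly $h$. Therefore
\[
\sum_h\E[e^{-\sigma Y_h};Y_h\geq1]\leq1,
\]
which forces $\E[Y_h]\to\infty$. Since $\E[Z_{h+1}]\geq\frac{\sigma\tau}{1+\tau}\E[Y_h]$, the first claim follows.

Each node counted by $Z_h$ starts an independent copy of the experiment in its own subtree. So the process survives with positive probability if $\E[Z_h]>1$. We have $\E[Z_h]\geq\sigma^hp_h$, which exceeds $1$ for large $h$ if $\xi>1/\log\sigma$. By Lemma \ref{lem:crossing}, this holds for some $\tau<\tau_c$.
\end{proof}

\subsection{Large infections meet}

For the rest of the paper, fix $\tau>\tau_1(\sigma)$. Choose $h$ with $\E[Z_h]>6$. Define $Z^*$ like $Z_h$, with three changes: only arrows up to time $s_0$ count; $Z^*=0$ if the tree has more than $M$ nodes up to depth $h$; and $Z^*=0$ if the root has a mark in $[0,1]$. By Harris' inequality and monotone convergence, $\E[Z^*]>2$ for large integers $s_0$ and $M$. By continuity, this remains true with $\sigma$ replaced by $(1-2\delta)\sigma$, for some $\delta>0$.

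Set aside a fixed set $W$ of $\lfloor\delta N\rfloor$ nodes, and let
\[
L=s_0\lceil\log_2N\rceil+2.
\]
Call a point $(v,u)$ \emph{forward large} if the infection started from it in the graph $G_N-W$ keeps each of at least $N^{2/3}$ nodes infected throughout some unit time interval contained in $[u,u+L]$. The intervals may differ from node to node. \emph{Backward large} points are defined by reversing time and arrows.

We will reveal the graph and the graphical representation together. Give every pair of nodes an edge indicator and two arrow processes, and give every node a process of marks, all independently. During an exploration some nodes are \emph{spent}, and some unspent nodes are \emph{waiting}. We only inspect variables that involve a spent node. The variables that involve only unspent nodes are thus independent of the history. A node is \emph{free} if it is not spent, not waiting and not in $W$. All our explorations use $o(N)$ nodes.

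A \emph{step} from an unspent node $v$, at a time $u$ determined by the history, goes as follows. Choose $\lfloor(1-2\delta)N\rfloor$ free nodes other than $v$. Among them, build the breadth-first tree from $v$ up to depth $h$, inspecting one pair at a time and stopping if more than $M$ nodes are found. On this tree, run the experiment that defines $Z^*$, starting at time $u$. The nodes it counts are the \emph{children}. They become waiting, each with the time at which it first receives the infection. All other nodes found, including $v$, become spent.

The breadth-first tree converges in law to a Galton-Watson tree of mean $(1-2\delta)\sigma$. So for large $N$, the numbers of children in successive steps are i.i.d., bounded by $M$, and have mean at least $2$.

\begin{lemma}\label{lem:attempt}
Let $v$ be unspent and let $u$ be determined by the history. There is an exploration, called an \emph{attempt} from $(v,u)$, which uses at most $N^{4/5}$ nodes and succeeds with conditional probability at least $c_1>0$. On success, $v$ has no mark in $[u,u+1]$, and the infection from $(v,u+1)$ keeps each of at least $N^{2/3}$ nodes infected throughout a unit interval contained in $[u,u+L-1]$. The paths involved use no node of $W\setminus\{v\}$.
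\end{lemma}

\begin{proof}
With probability $e^{-1}$, node $v$ has no mark in $[u,u+1]$. In that case, make a step from $(v,u+1)$, then from its children, and so on for $g=\lceil\log_2N\rceil$ generations. Stop and declare success as soon as $N^{3/4}$ children have been born in total.

Consider a Galton-Watson process with mean $m\geq2$ and offspring bounded by $M$. Its generation $g$ has second moment at most $(1+M^2)m^{2g}$. By the Paley-Zygmund inequality, this generation has at least $m^g/2\geq N/2$ members with probability at least $1/(4+4M^2)$. This bounds the success probability from below.

On success, at least $N^{3/4}/M\geq N^{2/3}$ nodes have a child. Each of them is infected by time $u+1+(g-1)s_0$ and then has no mark for one unit of time.
\end{proof}

Let $n_1=\lceil K\log N\rceil$ and $n_0=(M+1)n_1$, where the constant $K$ will be chosen later. The next lemma says that an infection which visits more than $n_0$ nodes almost certainly takes off, however long it needed to visit them.

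\begin{lemma}\label{lem:takeoff}
There is a $c_2>0$, not depending on $K$, such that for large $N$ and all $x$ and $s$ the following event has $\P$-probability at most $2e^{-c_2n_1}$: we have $|R_s^x|>n_0$, but $(x,0)$ reaches no forward large point at an integer time in $[0,s+n_1s_0+1]$.
\end{lemma}

\begin{proof}
Make $n_1$ steps. The first is from $(x,0)$, and each later one is from a waiting node if there is one. If no node is waiting, inspect all variables that involve spent nodes. They determine the first time at which $I^x$ infects an unspent node. If this happens by time $s$, make the next step from that node at that time. Otherwise give up.

At most $n_0$ nodes are ever spent in this procedure, so on the event $|R_s^x|>n_0$ we do not give up. By Hoeffding's inequality, the probability that we complete the steps with fewer than $\frac32n_1$ children is at most $e^{-n_1/(2M^2)}$. Otherwise at least $n_1/2$ children are still waiting at the end. They lie outside $W$, and they are infected from $(x,0)$ at times $u\leq s+n_1s_0$.

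Make an attempt from $\lceil n_1/2\rceil$ of them. All attempts fail with probability at most $(1-c_1)^{n_1/2}$. If the attempt from $(v,u)$ succeeds, then $(v,\lceil u\rceil)$ is forward large and is reached from $(x,0)$.
\end{proof}

Next we connect forward large points to backward large ones. As in \cite{LS}, this is a birthday argument. The two infections need not be large at the same moment, so we let stars in $W$ store the infection in between.

\begin{lemma}\label{lem:meet}
There is an event $\mathcal G$, depending only on the graph and holding w.h.p., such that the following is true for large $N$.
\begin{enumerate}
\item For every $j$, the probability that no point $(v,j)$ is both forward and backward large is at most $e^{-c(\log N)^2}$.
\item For all $x,y$ and $2L\leq j-i\leq4L$, the probability that $\mathcal G$ holds, $(x,i)$ is forward large, $(y,j)$ is backward large and $(x,i)\not\to(y,j)$ is at most $e^{-cN^{1/6}}$.
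\end{enumerate}
\end{lemma}

\begin{proof}
Spend a free node $v$ and look for two free neighbours $v_1,v_2$, which become waiting. With probability bounded away from zero they exist, $v$ has no mark in $[j-1,j+1]$, there is an arrow from $v$ to $v_1$ in $[j,j+1]$, and there is an arrow from $v_2$ to $v$ in $[j-1,j]$. Make an attempt from the end of the first arrow, and a time-reversed attempt from the start of the second. If both succeed, $(v,j)$ is forward and backward large. Repeating this $\lceil(\log N)^2\rceil$ times proves the first statement.

On a star with $k$ leaves, started from its centre, let $\pi_k$ be the probability that the centre is infected at time $1$. For $\eta<\frac12$, the centre has no mark in $[0,\eta]\cup[1-\eta,1]$ with probability $e^{-2\eta}$. Each leaf independently has a positive chance of carrying the infection from the first of these intervals to the second. Hence $\pi_k\to1$. Since $L=O(\log N)$, we can fix $k$ such that $\pi_k^{4L}\geq N^{-1/6}$. Let $\mathcal G$ be the event that the graph induced on $W$ has at least $cN$ components that are stars with $k$ leaves.

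Condition on this induced graph and on all variables that involve no node of $W$. Suppose that $(x,i)$ is forward large and $(y,j)$ is backward large. Choose disjoint sets $X$ and $Y$ of $\lfloor N^{2/3}/2\rfloor$ nodes that witness these two properties, together with their unit intervals.

The centre of a given star receives an arrow from some node of $X$, during that node's interval, with probability at least $cN^{-1/3}$. Independently, and with the same bound, it sends an arrow to some node of $Y$ during that node's interval. The second arrow comes later than the first, by at most $4L$. The star carries the infection from one to the other with probability at least $e^{-1}\pi_k^{4L}$. So each star connects $(x,i)$ to $(y,j)$ with probability at least $cN^{-5/6}$, independently of the other stars. The second statement follows.
\end{proof}

The following proposition summarizes this section. It reduces mixing to the question of how long an infection can stay small.

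\begin{proposition}\label{prop:main}
For every $\gamma>0$, w.h.p.\ $\P_G(T\leq N^\gamma)\leq1/N$. Moreover, if $K$ is large enough, the following holds. Let $s=s(N)$ be a positive integer, bounded by a power of $N$, such that w.h.p.
\begin{equation}\label{eq:trapped}
\max_{x\in\C_N}\P_G(I_s^x\neq\emptyset,\ |R_s^x|\leq n_0)\leq e^{-n_0}.
\end{equation}
Then w.h.p.\ $d(4s+C\log N)\leq1/N$.
\end{proposition}

\begin{proof}
Suppose that neither exceptional event of Lemma \ref{lem:meet} occurs for any nodes and any integer times in some interval. Then within this interval
\begin{equation}\label{eq:chain}
(x,i)\to(y,j)\quad\text{whenever $(x,i)$ is forward large, $(y,j)$ is backward large and $j-i\geq2L$.}
\end{equation}
Indeed, divide $[i,j]$ into pieces with integer lengths in $[2L,4L]$, and at each division time pass through a point that is both forward and backward large. Since large points belong to $\C_N$, this also gives an infection path in $\C_N$ across the whole interval. A union bound and Markov's inequality prove the first claim.

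Choose $\gamma_0$ such that w.h.p.\ $8N\rho^{-D}\leq N^{\gamma_0}$, where $D$ is the diameter of $\C_N$. Choose $K$ such that $e^{-c_2n_1}$ and $e^{-n_0}$ are at most $N^{-\gamma_0-4}$. Put $s'=s+n_1s_0+1$ and $t=2s'+2L$.

Let $\mathcal B$ be the union of the following events: the event of Lemma \ref{lem:takeoff} for some $x$; its time reversal, started at time $t$, for some $y$; and the exceptional events of Lemma \ref{lem:meet} for integer times in $[0,2t]$. Then $\P(\mathcal B)\leq5N^{-\gamma_0-3}$ for large $N$. So w.h.p.\ $\mathcal G$ holds and $\P_G(\mathcal B)\leq N^{-\gamma_0-2}$.

Outside $\mathcal B$ we have $T>2t$. Suppose that in addition $x,y$ form a mismatch of $[0,t]$. Then the forward infection from $(x,0)$ and the backward infection from $(y,t)$ both live for at least $s$ units of time. If both visited more than $n_0$ nodes in that time, they would reach a forward large point at an integer time $i\leq s'$ and a backward large point at an integer time $j\geq s'+2L$. By \eqref{eq:chain} we would have $(x,0)\to(y,t)$, a contradiction. Hence, by \eqref{eq:trapped} and duality,
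\[
\P_G([0,t]\text{ has a mismatch})\leq\P_G(\mathcal B)+2Ne^{-n_0}.
\]
Lemma \ref{lem:upper} now applies with $\beta\leq4N^{-\gamma_0-2}$ and gives $d(2t)\leq1/N$.
\end{proof}

\subsection{Two properties of the graph}

Long paths control the mixing time, and we need to know how long they can be. The first lemma bounds the distance from any node to a place where the infection can take off. It rests on the estimate for thin neighbourhoods that also underlies the diameter of the giant component \cite{RW}. Note that $\log(1/\sigma_*)=\sigma-\log\sigma-\sigma_*$.

\begin{lemma}\label{lem:near}
Let $\eps>0$, $\ell=\lceil(1+\eps)\log N/\log(1/\sigma_*)\rceil$ and $\omega=\lceil(\log N)^2\rceil$. W.h.p., every $x\in\C_N$ is within distance $\ell$ of a node $z$ with $\P_G(|R_L^z|>n_0)\geq1/(2\omega)$.
\end{lemma}

\begin{proof}
Let $X_k$ be the number of nodes at distance $k$ from $x$. Call $x$ thin if $1\leq X_k<\omega$ for all $k\leq\ell$. Given the earlier values, $X_{k+1}$ is binomial with parameters $N-\sum_{i\leq k}X_i$ and $1-(1-\sigma/N)^{X_k}$. Along a thin trajectory, each transition probability is at most $1+O(\omega^2\ell/N)$ times the corresponding Poisson($\sigma X_k$) probability. Let $f_k$ be the $k$-th iterate of $f(u)=e^{\sigma(u-1)}$. Comparing with the Galton-Watson process, we find
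\[
\P(x\text{ is thin})\leq C\bigl(f_\ell(1-1/\omega)-f_\ell(0)\bigr).
\]
The map $f$ has a repelling fixed point at $1$ and an attracting fixed point $q<1$ with $f'(q)=\sigma_*$. After $O(\log\omega)$ iterations, both starting points are in an interval around $q$ on which $f'\leq\sigma_*^{1/(1+\eps/2)}$. So the right-hand side is $o(1/N)$, and w.h.p.\ no node is thin.

Explore breadth-first from $x$, in a fixed order, until $\omega$ nodes at a common distance $k\leq\ell$ have been found. Call this set $\Sigma(x)$. It exists if $x\in\C_N$ is not thin. Let the nodes at distance less than $k$ be spent, let those of $\Sigma(x)$ be waiting, and make an attempt from each of the latter at time $0$. This shows that
\[
\P\bigl(\Sigma(x)\text{ exists and }|R_L^z|\leq n_0\text{ for all }z\in\Sigma(x)\bigr)\leq(1-c_1)^\omega.
\]
By Markov's inequality and a union bound, w.h.p.\ the $\P_G$-probability of this event is at most $\frac12$ for all $x$. One of the $\omega$ nodes of $\Sigma(x)$ then has the required property.
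\end{proof}

A \emph{pendant copy} of a rooted tree $F$ is an induced copy of $F$ that is joined to the rest of the graph by a single edge, at its root.

\begin{lemma}\label{lem:pendant}
Let $F=F_N$ be a rooted tree with $k=O(\log N)$ nodes, and let ${\rm aut}(F)$ be the number of automorphisms of the unrooted tree. If $N(\sigma e^{-\sigma})^k/{\rm aut}(F)\geq N^\eps$ for some $\eps>0$, then w.h.p.\ $\C_N$ contains two disjoint pendant copies of $F$.
\end{lemma}

\begin{proof}
Write $G_N$ as the union of two independent random graphs with edge probabilities $p'$ and $p''=1/(N(\log N)^2)$. Then $Np'=\sigma-O((\log N)^{-2})$. The number $X$ of components of the first graph that are isomorphic to $F$ satisfies
\[
\E[X]=\frac{N!\,(p')^{k-1}(1-p')^{k(N-k)+\binom k2-k+1}}{(N-k)!\,{\rm aut}(F)}=(1+o(1))\frac{N(\sigma e^{-\sigma})^k}{\sigma\,{\rm aut}(F)}
\]
and $\E[X(X-1)]\leq(1-p')^{-k^2}\E[X]^2$. So w.h.p.\ the first graph has $m=\lfloor N^{\eps/2}\rfloor$ such components, as well as a component of linear size.

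The second graph joins each of their roots to this large component independently, with probability at least $c/(\log N)^2$. W.h.p.\ at least $cm/(\log N)^2$ roots are joined. The expected number of these $m$ components that receive a new edge at the root and also another new edge is at most $mk(Np'')^2=O(m/(\log N)^3)$. So w.h.p.\ most of the joined components are pendant copies.
\end{proof}

\section{The three regimes}\label{sec:regimes}

For $\tau\leq\tau_c$ we verify \eqref{eq:trapped} as follows. Take $\ell$ and $\omega$ as in Lemma \ref{lem:near}, and let $u$ be a positive integer. From any infected node of $\C_N$, the infection reaches the node $z$ of that lemma by time $u$ with probability at least $p_\ell(u)$. So it visits more than $n_0$ nodes by time $u+L$ with probability at least $p_\ell(u)/(2\omega)$. This can be tried again for as long as the process is alive. Hence \eqref{eq:trapped} holds w.h.p.\ with
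\begin{equation}\label{eq:s}
s=(u+L)\left\lceil\frac{2\omega n_0}{p_\ell(u)}\right\rceil.
\end{equation}

\subsection{Fast mixing: $\tau\geq\tau_c$}

\begin{theorem}\label{thm:fast}
Let $\sigma>1$.
\begin{enumerate}
\item If $\tau>\tau_c$, there are $c,C>0$ such that w.h.p.\ $c\log N\leq\tmix\leq C\log N$.
\item If $\tau=\tau_c$, then for every $\gamma>0$, w.h.p.\ $\gamma\log N\leq\tmix\leq(\log N)^{17}$.
\end{enumerate}
\end{theorem}

\begin{proof}
W.h.p., $\C_N$ contains a path with $2n_0$ edges. From any node, take a shortest route to this path and then follow its longer part. This gives a self-avoiding path with at least $n_0$ edges. For $\tau>\tau_c$, Lemma \ref{lem:restart} therefore gives \eqref{eq:trapped} with $s=bn_0=O(\log N)$. For $\tau=\tau_c$, take $u=\ell^5$ in \eqref{eq:s}. By Lemma \ref{lem:crossing}, $s=O((\log N)^{16})$. Both upper bounds now follow from Proposition \ref{prop:main}.

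For the lower bounds, let $k=\lfloor\frac12\log N/(\sigma-\log\sigma)\rfloor$. By Lemma \ref{lem:pendant}, w.h.p.\ there are two disjoint pendant paths $U_1,U_2$ with $k$ nodes, each rooted at one end.

If $\tau>\tau_c$, let $A_i$ consist of the other end of $U_i$, and let $t=\eta k$. The infection is alive at time $t$ with probability at least $e^{-\eta k}$. It leaves $U_i$ by time $t$ with probability at most $(\tau t)^k/k!\leq(e\tau\eta)^k$. For small $\eta$ the ratio of the second bound to the first tends to zero, so Lemma \ref{lem:lower} gives $\tmix\geq\eta k$.

If $\tau=\tau_c$, let $A_i$ be the half of $U_i$ farthest from the root, and let $t=\gamma\log N$. By (F2), with probability tending to $1$ the infection is alive at time $t$ and has not reached the root. Lemma \ref{lem:lower} applies again.
\end{proof}

\subsection{Slow mixing: $\tau_1(\sigma)<\tau<\tau_c$}

Below $\tau_c$ a long path is hard to cross, but it does not sustain the infection. We therefore attach a reservoir to its end. The local survival threshold of the $\Delta$-ary tree tends to $0$ as $\Delta\to\infty$ \cite{Pemantle}. Above that threshold, the expected extinction time on the complete $\Delta$-ary tree of finite height grows exponentially in the number of nodes \cite{CMMV}. Since $\tau_1(\sigma)>0$, there are $\Delta\geq2$ and $c_3>0$, depending only on $\sigma$, such that for all $\tau\geq\tau_1(\sigma)$ and all large $m$ there is a complete $\Delta$-ary tree $H$ with
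\begin{equation}\label{eq:reservoir}
m\leq|H|\leq(\Delta+1)m\qquad\text{and}\qquad\E[T_H]\geq e^{c_3m}.
\end{equation}
Here $T_H$ is the extinction time on $H$ from full infection.

Let $v_0$ be the root of $H$. Let $F(m,k)$ consist of $H$ and a path $v_0,v_1,\ldots,v_k$, and root it at $v_k$. For $k\geq2$ it has at most $(\Delta!)^{|H|}$ automorphisms. Put
\[
K_\sigma=(\Delta+1)\bigl(\sigma-\log\sigma+\log(\Delta!)\bigr)/c_3.
\]
Then Lemma \ref{lem:pendant} applies to $F(m,k)$ if, for some $\eps>0$,
\begin{equation}\label{eq:cost}
(\sigma-\log\sigma)k+K_\sigma c_3m\leq(1-\eps)\log N.
\end{equation}

Start the process from the set $H$ in a pendant copy of $F(m,k)$. To infect $v_k$ by time $t$, it needs an arrow from $v_0$ to $v_1$ in $[0,t]$ that is followed by a path to $v_k$ inside $\{v_1,\ldots,v_k\}$. By \eqref{eq:xi},
\begin{equation}\label{eq:leak}
\P_G(I^H\text{ infects }v_k\text{ by time }t)\leq\tau t\,p_{k-1}\leq\tau t\,e^{-(k-1)/\xi}.
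\end{equation}

\begin{theorem}\label{thm:slow}
Let $\sigma>1$ and $\tau_1(\sigma)<\tau<\tau_c$.
\begin{enumerate}
\item For every $\eps>0$, w.h.p.
\[
\frac{1}{(\sigma-\log\sigma)\,\xi+K_\sigma}-\eps\leq\frac{\log\tmix}{\log N}\leq\frac{1}{(\sigma-\log\sigma-\sigma_*)\,\xi}+\eps.
\]
\item There is a $c>0$ such that for every $\eps>0$, w.h.p.\ $\|\mu_t^{\C_N}-\mu\|_{TV}\geq1-\eps$ for all $t\leq N^c$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $u=b\ell$ in \eqref{eq:s}, with $b$ as in Lemma \ref{lem:crossing}. Then
\[
\frac{\log s}{\log N}\leq\frac{(1+\eps)(1/\xi+\eps)}{\log(1/\sigma_*)}+o(1).
\]
Since $\eps$ is arbitrary, Proposition \ref{prop:main} gives the upper bound in the first statement.

For the lower bound, let $0<z<z'<1/((\sigma-\log\sigma)\xi+K_\sigma)$. Take $k=\lceil z'\xi\log N\rceil$ and $m=\lceil z'\log N/c_3\rceil$. Then \eqref{eq:cost} holds, so w.h.p.\ there are two disjoint pendant copies $U_1,U_2$ of $F(m,k)$. Start from the reservoir of $U_i$ and let $t=N^z$. By \eqref{eq:early} and \eqref{eq:reservoir}, the infection dies out by time $t$ with probability at most $N^{z-z'}$. By \eqref{eq:leak}, it leaves $U_i$ by time $t$ with probability $O(N^{z-z'})$. Lemma \ref{lem:lower} gives $\tmix\geq N^z$.

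For the second statement we use a reservoir that is infected for a long time at the start, but is usually healthy under $\mu$. Take $k=\lfloor\frac12\log N/(\sigma-\log\sigma)\rfloor$ and $m=\lceil\eta\log N\rceil$, with $\eta$ small. W.h.p.\ there is a pendant copy of $F(m,k)$. Let $\mathcal H$ be the set of configurations that meet its reservoir $H$. By \eqref{eq:early} and \eqref{eq:reservoir},
\[
\mu_t^{\C_N}(\mathcal H)\geq1-tN^{-c_3\eta}.
\]
It remains to show that $\mu(\mathcal H)\to0$.

Consider the process on $F(m,k)$ alone, during a time interval of length $C\log k$. It dies out if three independent events occur:
\begin{itemize}
\item there is no arrow between $v_0$ and $v_1$;
\item in the first unit of time, every node of $H$ has a mark and there is no arrow inside $H$;
\item no infection path inside $\{v_1,\ldots,v_k\}$ lasts for the whole interval.
\end{itemize}
By (F1), the third event has probability at least $\frac12$ if $C$ is large. So all three occur with probability at least $N^{-C\eta-o(1)}$. Let $t_1=e^{k/(2\xi)}$, which is a positive power of $N$ up to a constant factor. If $\eta$ is small enough, the process on $F(m,k)$ dies out by time $t_1$ with probability tending to $1$. Together with \eqref{eq:leak}, this gives $\P_G(I_{t_1}^H\neq\emptyset)\to0$.

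By the first part of the proof and Proposition \ref{prop:main}, there is a polynomial time $t_2\geq t_1$ such that w.h.p.\ $d(t_2)\leq1/N$ and $\P_G(T\leq t_2)\leq1/N$. By duality,
\[
\mu(\mathcal H)\leq\P_G(I_{t_2}^{\C_N}\cap H\neq\emptyset)+o(1)=\P_G(I_{t_2}^H\neq\emptyset)+o(1)\to0.
\]
\end{proof}

In all three regimes, mixing is much faster than extinction. This gives the usual signature of metastability, which for $\tau>\tau_c$ follows from \cite{SV}.

\begin{corollary}
Let $\sigma>1$ and $\tau>\tau_1(\sigma)$. The law of $T/\E_G[T]$ under $\P_G$ converges, in probability, to the exponential distribution with mean $1$.
\end{corollary}

\begin{proof}
Started from $\mu$, the extinction time is exponential, say with rate $\kappa$. Take a polynomial time $t$ such that w.h.p.\ $d(t)\leq1/N$ and $\P_G(T\leq2t)\leq1/N$. Then $\P_G(T>t+u)=e^{-\kappa u}+O(1/N)$, uniformly in $u\geq0$. The choice $u=t$ shows that $\kappa t\to0$, so $\kappa T$ is asymptotically exponential. By \eqref{eq:early} it is uniformly integrable, so $\kappa\E_G[T]\to1$.
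\end{proof}

As $\tau\uparrow\tau_c$, the ratio of the two exponents in Theorem \ref{thm:slow} tends to $(\sigma-\log\sigma)/(\sigma-\log\sigma-\sigma_*)$. This is about $1.03$ for $\sigma=4$ and $1.01$ for $\sigma=5$. The remaining difference arises because the lower bound uses bare paths, while the upper bound also allows paths that carry finite trees. We expect the lower bound to be the sharp one in this limit, but we have not proved this. Nor have we proved that $\log\tmix/\log N$ converges for fixed $\tau<\tau_c$.

\end{document}
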